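# Every finite p-group is a weak local Oort group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be algebraically closed of characteristic $p>0$. We determine the finite groups having a faithful action on $k[[z]]$ that lifts to characteristic zero. This solves the inverse Galois problem for the local lifting problem. Every finite $p$-group occurs. In every characteristic, however, some groups allowed by the Bertin obstruction do not occur, which answers a question of Chinburg, Guralnick and Harbater.

## 1. Introduction

A finite group $G$ is a *weak local Oort group* for $k$ if some faithful action of $G$ on $k[[z]]$ by $k$-automorphisms lifts to an action on $W[[Z]]$ by $W$-automorphisms. Here $W$ is a complete discrete valuation ring of characteristic $0$ with residue field $k$. The problem of determining these groups goes back to Matignon [Ma].

### Previous results

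- Cyclic groups occur. Indeed all their actions lift, by the Oort conjecture, proved by Obus–Wewers [OW] and Pop [Po].
- Elementary abelian $p$-groups occur (Matignon [Ma]).
- For $p=2$, the dihedral group of order $8$ occurs (Brewis [Br]; see also Weaver [We]), and so does $A_4$ (announced by Bouw, proved in [O3]).
- For groups with cyclic Sylow $p$-subgroup, the problem was solved by Obus [O1, Cor. 1.20], extending [BWZ]. The recent lifting theorems of Kalita–Ray [KR] also concern this class.
- Chinburg, Guralnick and Harbater [CGH, Thm. 1.8] classified the groups having an action with vanishing Bertin obstruction. These *GM groups* include all $p$-groups and all weak local Oort groups.

As far as I know, the only $p$-groups previously known to occur are those just listed. Question 1.9 of [CGH] asks whether every GM group occurs. Obus asks whether every $p$-group occurs, and conjectures that dihedral $2$-groups do [O2, Question 8.3, Conjecture 8.4].

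### New results

Let $G=P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. Each chief factor of $G$ inside $P$ is centralized by $P$ and is an irreducible $\mathbf F_p[C]$-module. Call $G$ *admissible* if $C=1$, or if both of the following hold:

- the centralizer $C_P(C)$ is cyclic;
- there is a faithful irreducible $\mathbf F_p[C]$-module $V$ such that every chief factor inside $P$ is isomorphic to $V$ or to the trivial module $\mathbf F_p$.

**Theorem A.** *For a finite group $G$ the following are equivalent.*

1. *$G$ is a weak local Oort group for $k$.*
2. *$G$ embeds in $\operatorname{Aut}_W W[[Z]]$ for some $W$ as above.*
3. *$G$ is admissible.*

*In (1) and (2), $W$ can be taken finite over the Witt ring $W(k)$.*

**Corollary 1.** *Every finite $p$-group is a weak local Oort group.*

**Corollary 2.** *For every $p$ there is a GM group that is not a weak local Oort group.*

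*Proof of Corollary 2.* Choose a prime $\ell\nmid p(p-1)$ modulo which $p$ is a square. Then $C=\mathbf Z/\ell$ has two non-isomorphic faithful irreducible modules $V_1,V_2$ over $\mathbf F_p$. The group $(V_1\oplus V_2)\rtimes C$ is not admissible. It satisfies [CGH, Def. 1.7], because nontrivial elements of $C$ fix no nonzero vector and $\gcd(|C|,p-1)=1$. ∎

For $p=2$ and $\ell=7$ this group has order $448$.

The main construction takes place in characteristic $p$. Put $O=k[[t]]$. The *inertia group* of a prime ideal consists of the elements that preserve it and act trivially on its quotient ring. Call an action on $O[[z]]$ by $O$-automorphisms *good* if it is faithful modulo $t$ and every height one prime has cyclic inertia group.

**Theorem B.** *Every admissible group has a good action.*

### The method

The plan resembles that of Amini, Baker, Brugallé and Rabinoff [ABBR]. They read a cover from its skeleton and residue curves. Conversely, they construct covers by designing a degenerate object whose local pieces lift, and then gluing. Their lifting theorem requires tame ramification, so it does not apply here.

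Necessity in Theorem A is read from one path in the skeleton of the disc and the residue curves along it; compare also [BrW]. For existence, Theorem B designs a degenerate cover with cyclic groups at all ends of its skeleton. The Oort conjecture then takes the place of tame lifting. Deforming in characteristic $p$ before lifting is the method of Pop [Po], also used in [O1] and [KR].

To prove Theorem B, we start with an elementary abelian group of order $|P|$ acting by generic translations. We exchange its factors, one at a time, for the chief factors of $G$. Each exchange twists the action by a solution of an embedding problem, glued from cyclic local solutions. The twist changes the equation so slightly that the disc remains a disc.

## 2. Necessity

The implication (1)⇒(2) is clear. Assume (2), and write $g(Z)=\sum a_i(g)Z^i$. The reduction of $a_1$ is a character $\theta:G\to k^\times$. Let $[\theta]$ be its Teichmüller lift.

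For a subgroup $C$ of order prime to $p$, the element
$$Z'=|C|^{-1}\sum_{\tau\in C}[\theta(\tau)]^{-1}\tau(Z)$$
is a coordinate with $\tau Z'=[\theta(\tau)]Z'$. So $\theta$ is injective on every such subgroup. Hence $P=\ker\theta$ is a $p$-group and $G=P\rtimes C$ with $C$ cyclic of order prime to $p$. Assume $C\ne1$ and take $Z=Z'$. Then
$$a_0(\sigma\sigma')=\sum_i a_i(\sigma')a_0(\sigma)^i,\qquad a_0(\tau\sigma\tau^{-1})=[\theta(\tau)]^{-1}a_0(\sigma)\quad(\tau\in C).$$

For $0\le r<1$ let $P_r=\{\sigma\in P:|a_0(\sigma)|\le r\}$. This is the stabilizer of the Berkovich point of radius $r$ centered at $0$. If $r>0$ is a value of $|a_0|$, the formulas show that $a_0$ induces a $C$-equivariant homomorphism
$$P_r\longrightarrow\{|a|\le r\}/\{|a|<r\}\cong k,$$
where $C$ acts on $k$ by $\theta^{-1}$. Its kernel is the next group in the chain. Every irreducible submodule of this copy of $k$ is isomorphic to the faithful module $V=\mathbf F_p[\theta(C)]$.

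On $P_0C$ the map $a_1$ is a homomorphism to $W^\times$. It is injective because $W$ has characteristic $0$. So $P_0C$ is cyclic, and the second formula gives $C_P(C)=P_0$. The Jordan–Hölder theorem for groups with operators now shows that $G$ is admissible. ∎

## 3. Theorem B implies sufficiency

We use three published results.

- **Harbater–Katz–Gabber** [Ka, Thm. 1.4.1]. A faithful action of $G$ on $k[[z]]$ is the local action of a $G$-cover of $\mathbf P^1_k$ that is totally ramified at $\infty$, tame at $0$ and étale elsewhere.
- **Bertin–Mézard** [BM, Thm. 3.3.4]. The deformation functor of a smooth projective curve with faithful $G$-action is formally smooth over the product of the deformation functors of its local actions, one for each ramified orbit.
- **The Oort conjecture** [OW], [Po, Thm. 1.1]. Over any algebraically closed field of characteristic $p$, a smooth projective $G$-curve with cyclic stabilizers lifts to characteristic $0$.

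Take a good action, with reduction $\phi$ modulo $t$. We show that $\phi$ lifts.

Pull back the Harbater–Katz–Gabber cover of $\phi$ along a map from a genus $2$ curve to $\mathbf P^1$ that is étale over $0$ and $\infty$. We get a smooth connected $G$-curve $Y$ of genus at least $2$. Its local action is $\phi$ at each point over $\infty$, and its other stabilizers are tame.

By Bertin–Mézard and algebraization, $Y$ deforms to a smooth projective $G$-curve $\mathcal Y/O$ whose local actions over $\infty$ are isomorphic to the good action modulo every power of $t$.

Let $J\subset G$ be noncyclic. For the good action, the ideal of the $J$-fixed scheme lies in no height one prime, so it contains some $t^c$. This can be checked modulo $t^{c+1}$. So the same holds on $\mathcal Y$ at every $J$-fixed point of $Y$. By properness, $\mathcal Y^J$ has empty generic fiber. Thus the geometric generic fiber of $\mathcal Y$ has cyclic stabilizers, and it lifts to characteristic $0$.

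Let $\mathcal H$ parametrize smooth projective curves of this genus with a $G$-action and a basis of $H^0(\omega^{\otimes3})$. It is a scheme of finite type over $\mathbf Z$, by [DM, §1]. Let $\mathcal H'$ be the schematic closure of $\mathcal H_{\mathbf Q}$.

A choice of basis for $\mathcal Y$ gives a map $\operatorname{Spec}O\to\mathcal H$. The generic point lands in $\mathcal H'$, so the closed point does too. The scheme $\mathcal H'_{W(k)}$ is flat and of finite type over $W(k)$. Hence each of its $k$-points lifts to a discrete valuation ring finite over $W(k)$. So $Y$ lifts with its action, and completing at a point over $\infty$ lifts $\phi$. ∎

It remains to prove Theorem B.

## 4. Discs and models

Fix $C$ and $V$, taking $V=\mathbf F_p$ if $C=1$. The module $V$ is a line over a finite field on which $C$ acts by scalars. So there are a faithful character $\theta:C\to k^\times$ and an additive injection $\iota:V\to k$ with
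$$\iota(\tau m)=\theta(\tau)^{-1}\iota(m).$$
We regard $\theta$ as a character, and $C$-modules as modules, of any group with quotient $C$. An additive map $\lambda$ from an $\mathbf F_p[C]$-module to a $k$-algebra with $C$-action is *$\theta$-equivariant* if
$$\tau(\lambda(m))=\theta(\tau)\lambda(\tau m).$$
For example, $\iota$ is $\theta$-equivariant.

### Discs

A *base* is a ring $B=O[[u]]$ in finitely many variables $u$, with $C$ acting trivially on $O$ and linearly on the $k$-span of $u$.

Let $H=\Pi\rtimes C$ with $\Pi$ a finite $p$-group, acting on $B$ through $C$. An *$H$-disc* is a ring $T=B[[z]]$ with a faithful $H$-action extending the action on $B$, such that $C$ acts on $z$ by a faithful character. A *coordinate* is an element $z'$ for which $(t,u,z')$ is the maximal ideal. Then $T=B[[z']]$.

**Lemma 1.** *Let $T$ be an $H$-disc, let $R=T^\Pi$, and let $\Pi'\subset\Pi$ be normal in $H$.*

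*(a) We have $T^{\Pi'}=B[[\prod_{\sigma\in\Pi'}\sigma z]]$. This is an $H/\Pi'$-disc, over which $T$ is free with basis $1,z,\dots,z^{|\Pi'|-1}$.*

*(b) Let $x$ be a coordinate of $R$ that is a $C$-eigenvector. Let $B'=O'[[u']]$ be a base, with $O'=k[[t']]$ finite over $O$. Let $\rho:R\to R'=B'[[x]]$ be a local $C$-equivariant $O$-algebra map with*
$$\rho(x)=x,\qquad \rho(u)\subset(t',u',x^2).$$
*Then $T'=T\otimes_RR'$ equals $B'[[z]]$. If $H$ acts faithfully on $T'$, then $T'$ is an $H$-disc and $(T')^{\Pi'}=T^{\Pi'}\otimes_RR'$.*

*Proof.* (a) Modulo $(t,u)$, the norm of $z$ is a unit times $z^{|\Pi'|}$. Weierstrass division gives freeness over the power series ring in this norm. That ring is normal, so it is the invariant ring by comparison of degrees.

(b) The $\Pi$-norm of $z$ is a coordinate of $R$. The condition on $\rho$ makes its image a coordinate of $R'$. This image lies in $zT'$, and $T'=R'[z]$, so $T'/(t',u',z)=k$. The ring $T'$ is complete local of dimension $\dim B'+1$, hence equals $B'[[z]]$. For the last assertion, apply the same argument to $T^{\Pi'}$ and use (a). ∎

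### Models

Let $E$ be a finite $\mathbf F_p[C]$-module. For a basis $(e_i)$ of $E$, introduce variables $v'(e_i)$ and $v''(e_i)$, and call this set of variables $U_E$. Extend $v',v''$ additively to $E$. Let $C$ act on $B_E=O[[U_E]]$ so that both maps are $\theta$-equivariant.

**Definition.** Let $G=P\rtimes C$. A *model for $(G,E)$* consists of

- an $(E\rtimes G)$-disc $T=B_E[[z]]$ with $\tau z=\theta(\tau)z$ for $\tau\in C$;
- a coordinate $x$ of $R=T^{E\times P}$ on which $C$ acts by a faithful character;
- a nonzero $a\in O$ and an integer $N\ge0$ divisible by $|C|$.

We require two conditions.

**(M1)** Each $e\in E$ acts by $z\mapsto z+v(e)$, where $v=av'+x^Nv''$.

**(M2)** With $S=T^E$, the action of $G$ on $S^\circ=S/(U_E)$ is good.

In a model we put
$$A(X)=\prod_{e\in E}(X+v(e)),\qquad y=A(z).$$
The polynomial $A$ is additive, $S=B_E[[y]]$, and $S^\circ=O[[y]]$. Write $f^\circ$ for the image in $S^\circ$ of $f\in S$.

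For $g\in G$ we have $g(v(e))=\theta(g)v(ge)$. It follows that $gz-\theta(g)z$ is $E$-invariant:
$$gz-\theta(g)z\in S.\tag{1}$$

After a base change as in Lemma 1(b), the action remains faithful provided that $v$ remains injective and $G$ remains faithful on the base change of $S$.

**Proposition 2.** *Let $\widetilde G=\widetilde P\rtimes C$ be admissible with respect to $V$. Let $M\subset\widetilde P$ be a minimal normal subgroup of $\widetilde G$, and put $G=\widetilde G/M$. If $(G,M\oplus E')$ has a model, then so does $(\widetilde G,E')$, after a finite extension of $O$.*

*Proof of Theorem B from Proposition 2.* Choose a chief series $P=P_0\supset\dots\supset P_s=1$ of $G$ inside $P$. Put
$$G_i=G/P_i,\qquad E_i=\bigoplus_{j>i}P_{j-1}/P_j.$$
Each $G_i$ is admissible, because $C_P(C)$ surjects onto $C_{P/P_i}(C)$ by coprimality.

The pair $(C,E_0)$ has a model. Take $a=1$ and $N=0$, define the action by $ez=z+v(e)$ and $\tau z=\theta(\tau)z$, and put $x=A(z)$. By induction $(G,0)$ has a model, and (M2) is then Theorem B. ∎

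## 5. Proof of Proposition 2

Put $E=M\oplus E'$ and $U=U_E$, and fix a model for $(G,E)$. Tensor products with $M$ are over $\mathbf F_p$.

### Step 1. Marked points and local groups

A *point* is a prime $\beta=(y-b_\beta)$ of $S^\circ$ with $b_\beta\in tO$. Its stabilizer $I_\beta\subset G$ equals its inertia group, so it is cyclic.

For $g\ne1$, the series $(gy-y)^\circ$ is nonzero modulo $t$. Extend $O$ so that each of these series is a unit times a product of factors $y-b$. Goodness is preserved, since inertia groups can only shrink. Let $\mathcal B$ consist of the finitely many points with nontrivial stabilizer, together with $\dim M$ free $G$-orbits.

Choose representatives of the orbits in $\mathcal B$. For each representative $\beta$, choose a cyclic subgroup $J_\beta\subset\widetilde G$ mapping onto $I_\beta$, and put
$$M_\beta=J_\beta\cap M.$$
This group has order at most $p$ and is centralized by $I_\beta$. Define these groups at the other points by conjugation, so that $M_{g\beta}=gM_\beta$. We impose two requirements.

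**(a)** The groups $M_\beta$ span $M$. This is arranged on the free orbits, where $J_\beta$ can be any line in $M$.

**(b)** If $C\ne1$, take the $C$-fixed point $o=(y)$ as a representative. We require $M_o=M$ if $M$ is the trivial module, and $M_o=0$ if $M\cong V$.

To justify (b), suppose first that $M$ is trivial. The full preimage of $I_o$ is a central extension of a cyclic group, so it is abelian. It contains $C$, so it lies in the cyclic group $C_{\widetilde P}(C)\times C$. We take it as $J_o$. If $M\cong V$, then $M_o\subset V^C=0$ automatically.

### Step 2. Separating the ramification divisor

Put
$$\Delta=\prod_{g\in G}g\Big(\prod_{h\in G\setminus\{1\}}(hy-y)\prod_{\beta\in\mathcal B}(y-b_\beta)\Big)\in S^G.$$
Then $\Delta^\circ$ is a unit times $\Phi_0=\prod_{\beta\in\mathcal B}(y-b_\beta)^{n_\beta}$, with all $n_\beta\ge1$. Write $\mathfrak n=(t,y)S$.

**Lemma 3.** *After a base change of the model that leaves $S^\circ$ unchanged, $\Delta$ is a unit times $\prod_{\beta\in\mathcal B}\Delta_\beta$, where:*

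*(i) $\Delta_\beta^\circ=(y-b_\beta)^{n_\beta}$, and $g\Delta_\beta$ is a unit times $\Delta_{g\beta}$;*

*(ii) $\Delta_\beta\in\mathfrak n$, and $(\Delta_\beta,\Delta_\gamma)$ contains a power of $\mathfrak n$ whenever $\beta\ne\gamma$.*

*Proof.* Let $\delta\in O\setminus\{0\}$ be the product of the pairwise resultants of the polynomials $(y-b_\beta)^{n_\beta}$. Choose a positive multiple $\ell$ of $|C|$ with $(t,y)^\ell\subset(t\delta^2,\Phi_0)$ in $O[[y]]$. Apply Lemma 1(b) to
$$v'\mapsto t^\ell v',\qquad v''\mapsto x^\ell v''.$$
The result is a model, with $(a,N)$ replaced by $(at^\ell,N+\ell)$.

Let $\mathfrak m$ be the maximal ideal of the new ring $S$. In this ring $x\in\mathfrak n+x\mathfrak m$, so $x\in\mathfrak n$. Hence
$$\Delta-\Delta^\circ\in\mathfrak n^\ell\,(U)\subset\mathfrak m\,(t\delta^2,\Phi_0).$$
By Nakayama's lemma, $(t\delta^2,\Delta)=(t\delta^2,\Phi_0)$.

Let $\Phi\in B_E[y]$ be the Weierstrass polynomial of $\Delta$. Uniqueness of Weierstrass preparation gives $\Phi\equiv\Phi_0$ modulo $t\delta^2$ and modulo $(U)$, hence modulo $t\delta^2(U)$.

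The multiplication map on tuples of monic polynomials has Jacobian $\pm\delta$ at the given factorization of $\Phi_0$. The Newton form of Hensel's lemma therefore gives a monic factorization
$$\Phi=\prod_\beta\Delta_\beta,\qquad \Delta_\beta\equiv(y-b_\beta)^{n_\beta}\pmod{t\delta\,(U)}.$$
The resultant of $\Delta_\beta$ and $\Delta_\gamma$ is then a unit times a power of $t$, and $\Delta_\beta\equiv y^{n_\beta}$ modulo $t$. This proves (ii).

Finally, $S$ is factorial, and a prime factor $\pi$ of $\Delta$ divides $\Delta_\beta$ exactly when $\pi^\circ\in\beta$. This description is $G$-equivariant, which proves (i). ∎

Every prime of $S[1/\Delta]$ has trivial inertia group. So for each subgroup $I\subset G$, this ring contains an element of $I$-trace $1$. Consequently, for every $\mathbf F_p[I]$-module $X$,
$$H^i(I,X\otimes S[1/\Delta])=0\quad(i>0),\qquad\text{and every invariant is a trace.}\tag{2}$$

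### Step 3. Gluing a solution of the embedding problem

Let $\mathcal N=M\otimes S[1/\Delta]$, with the diagonal $G$-action and the operator $\wp(m\otimes f)=m\otimes(f^p-f)$. Put
$$\mathcal N_\beta=M_\beta\otimes S[1/\Delta]+M\otimes S\Big[1\Big/\prod_{\gamma\ne\beta}\Delta_\gamma\Big].$$
These are the elements whose pole along $\Delta_\beta$ lies in the direction $M_\beta$. Each $\mathcal N_\beta$ is $\wp$-stable, and $g\mathcal N_\beta=\mathcal N_{g\beta}$.

**Lemma 4.** *There are $F\in\bigcap_\beta\mathcal N_\beta$ and a $1$-cocycle $c:\widetilde G\to\mathcal N$ such that*
$$c(m)=m\otimes1\quad(m\in M),\qquad gF-F=\wp c(g)\quad(g\in\widetilde G).\tag{3}$$

*Proof.* By (2) and inflation–restriction, $m\mapsto m\otimes1$ extends to a cocycle $c$. The cocycle $\wp c$ factors through $G$, so it is the coboundary of some $F\in\mathcal N$. We must correct the poles of $F$.

Put $Q_\beta=\mathcal N/\mathcal N_\beta$ and $Q=\bigoplus_\beta Q_\beta$. We first show that $\mathcal N\to Q$ is surjective. By (a), $Q_\beta$ is generated by elements $m\otimes f$ with $m\in M_\gamma$ and $\gamma\ne\beta$. By Lemma 3(ii), the elements $\Delta_\beta$ and $\prod_{\alpha\ne\beta,\gamma}\Delta_\alpha$ are comaximal in $S[1/\Delta_\gamma]$. So we can write $f=f_1+f_2$ with
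$$f_1\in S\Big[1\Big/\prod_{\alpha\ne\beta}\Delta_\alpha\Big],\qquad f_2\in S[1/(\Delta_\beta\Delta_\gamma)].$$
The element $m\otimes f_2$ has the required image in $Q_\beta$ and has image zero in every other summand. This proves surjectivity.

Let $\beta$ be an orbit representative. Modulo $M_\beta\otimes S[1/\Delta]$, the restriction of $c$ to $J_\beta$ factors through $J_\beta/M_\beta=I_\beta$. By (2), it is the coboundary of some
$$s_\beta\in(M/M_\beta)\otimes S[1/\Delta].$$
In this module, $F-\wp s_\beta$ is $I_\beta$-invariant. So it equals $\operatorname{Tr}_{I_\beta}\psi_\beta$ for some $\psi_\beta$.

The image of $c$ in $Q$ factors through $G$. Moreover $Q$ is the sum, over the representatives, of the modules $\operatorname{Ind}_{I_\beta}^GQ_\beta$. By Shapiro's lemma in degrees $0$ and $1$, the image of $c$ is the coboundary of an element of $Q$ whose components at the representatives are the images of the $s_\beta$. Lift this element to $s\in\mathcal N$.

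Also choose $\psi\in\mathcal N$ whose components in $Q$ are the images of the $\psi_\beta$ at the representatives and zero elsewhere. The image of
$$F'=F-\wp s-\operatorname{Tr}_G\psi$$
in $Q$ is $G$-invariant and vanishes at every representative. So it is zero. The element $F'$ and the cocycle $g\mapsto c(g)-(gs-s)$ satisfy (3). ∎

Fix such a pair $(F,c)$, and choose $n\ge1$ with $\Delta^nF\in M\otimes S$.

### Step 4. Translations that cancel the poles

Let $\widetilde\Lambda$ be the $R$-module of additive maps $\lambda:M\to R$ such that
$$\lambda(M_\beta)\subset\Delta_\beta^nS\quad\text{for all }\beta\in\mathcal B.$$
By (a), these maps take values in the maximal ideal. Let $\Lambda\subset\widetilde\Lambda$ consist of the $\theta$-equivariant maps. Choose $\lambda_1,\dots,\lambda_r\in\Lambda$ generating the $R$-module $R\Lambda$.

For a height one prime $\mathfrak q$ of $S^\circ$, put
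$$K(\mathfrak q)=\{m\in M:\lambda_j(m)^\circ\in\mathfrak q\text{ for all }j\}.$$

**Lemma 5.** *The maps $\lambda_j^\circ$ span $\operatorname{Hom}(M,\operatorname{Frac}S^\circ)$ over $\operatorname{Frac}S^\circ$. Moreover $K(\beta)\subset M_\beta$ for $\beta\in\mathcal B$, and $K(\mathfrak q)=0$ for $\mathfrak q\notin\mathcal B$.*

*Proof.* The group $C$ acts on $\widetilde\Lambda$ by
$$(\tau*\lambda)(m)=\theta(\tau)^{-1}\tau(\lambda(\tau^{-1}m)),$$
with invariants $\Lambda$. Each eigenvector becomes invariant after multiplication by some $x^i$ with $0\le i<|C|$. So $\xi\widetilde\Lambda\subset R\Lambda$, where $\xi=x^{|C|-1}$.

We have $\Delta^n\operatorname{Hom}(M,\mathbf F_p)\subset\widetilde\Lambda$. This proves the spanning assertion. It also gives $K(\mathfrak q)=0$ when $\mathfrak q\notin\mathcal B$ and $\xi^\circ\notin\mathfrak q$.

For $\beta\in\mathcal B$, let $\Theta\in R$ be the $P$-norm of $\prod_{\gamma\notin P\beta}\Delta_\gamma^n$. Then $\Theta^\circ\notin\beta$. If $\varphi:M\to\mathbf F_p$ kills $M_\beta$, then $\Theta\varphi\in\widetilde\Lambda$, because $M_\gamma=M_\beta$ for $\gamma\in P\beta$. So $K(\beta)\subset M_\beta$ when $\xi^\circ\notin\beta$.

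It remains to treat $C\ne1$ and $x^\circ\in\mathfrak q$. Since $(S^\circ)^P=O[[x^\circ]]$, these primes form one $P$-orbit. The orbit contains $o$, because $C$ acts trivially on $S^\circ/o$ and by a nontrivial character on $x$.

If $M$ is trivial, then $M_o=M$ and there is nothing to prove. If $M\cong V$, then $M_o=0$. In that case let $\Theta$ be the $G$-norm of $\prod_{\gamma\notin Po}\Delta_\gamma^n$. Then $\Theta\iota\in\Lambda$, and this map is injective modulo each prime of $Po=Go$. ∎

Introduce $C$-invariant variables $w=(w'_j,w''_j)_{1\le j\le r}$. Let $R_1$ be the quotient of $R[[w]]$ by the relations
$$v'(m)=\sum_jw'_j\lambda_j(m),\qquad v''(m)=\sum_jw''_j\lambda_j(m)\qquad(m\in M).$$
The ideal of relations is $C$-stable. The right sides lie in the square of the maximal ideal, so the formal implicit function theorem eliminates the variables $U_M$. Thus
$$R_1=B_1[[x]],\qquad B_1=B_{E'}[[w]],$$
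and $U_M$ maps into the ideal $(w)$. Lemma 1(b) gives
$$T_1=T\otimes_RR_1=B_1[[z]],\qquad S_1=S\otimes_RR_1=B_1[[y]].$$
We keep the same names for the images of elements. We have $S_1/(U_{E'},w)=S^\circ$ equivariantly, and
$$v(m)=\sum_j(aw'_j+x^Nw''_j)\lambda_j(m)\qquad(m\in M).\tag{4}$$

Put $D=S_1/(U_{E'})=S^\circ[[w]]$. As a series in $w$, the image of $v(m)$ in $D$ has no constant term. Its linear term is
$$L_m=\sum_j\big(aw'_j+(x^\circ)^Nw''_j\big)\lambda_j(m)^\circ.\tag{5}$$
By Lemma 5, $\mathbf F_p$-independent elements $m$ give forms $L_m$ that are independent over $\operatorname{Frac}S^\circ$. In particular $v$ is injective on $M$. Modulo $(w)$ it kills $M$ and is injective on $E'$. So it is injective on $E$, and $T_1$ is an $(E\rtimes G)$-disc.

### Step 5. The twist

Let $\mathcal K=\operatorname{Frac}S_1$. Choose a basis $(m_i)$ of $M$, write $F=\sum m_i\otimes F_i$, and form the étale algebra
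$$\mathcal K_F=\mathcal K[\omega_i]/(\omega_i^p-\omega_i-F_i),\qquad \omega=\sum m_i\otimes\omega_i.$$
By (3), the rule $g\omega=\omega+c(g)$ defines an action of $\widetilde G$ on $\mathcal K_F$ extending its action on $\mathcal K$. Here $g$ acts diagonally on $M\otimes\mathcal K_F$. The subgroup $M$ acts by translations, with invariants $\mathcal K$.

For an additive map $\lambda:M\to S_1$, write $\lambda(\omega)=\sum\lambda(m_i)\omega_i$. This does not depend on the basis.

**Lemma 6.** *The element $v(\omega)$ is integral over $S_1$, and $f=A(v(\omega))$ lies in $(w)S_1$.*

*Proof.* We show that each $\lambda_j(\omega)$ is integral. Since $S_1$ is normal, it suffices to check this at each height one prime $\mathfrak Q$. If $\Delta\notin\mathfrak Q$, all the $\omega_i$ are integral there.

Otherwise $\mathfrak Q$ contains exactly one $\Delta_\beta$, by Lemma 3(ii) and because $(t,y)S_1$ has height two. Choose the basis of $M$ to extend a basis of $M_\beta$. For $m_i\notin M_\beta$, the function $F_i$ is regular at $\mathfrak Q$ because $F\in\mathcal N_\beta$, so $\omega_i$ is integral there. For $m_i\in M_\beta$, the element $\Delta^n\omega_i$ is integral, and $\Delta^n$ divides $\lambda_j(m_i)$ locally at $\mathfrak Q$. So $\lambda_j(\omega)$ is integral. By (4), so is $v(\omega)$.

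The polynomial $A$ is additive and kills $v(M)$. Hence $f$ is $M$-invariant and lies in $\mathcal K$. Being integral, it lies in $S_1$. By (4), it lies in the ideal generated by $w$ in the integral extension $S_1[\lambda_1(\omega),\dots,\lambda_r(\omega)]$. Since $(w)S_1$ is prime, lying over gives $f\in(w)S_1$. ∎

Let $\widetilde H=E'\rtimes\widetilde G$. It acts on $T_1$ through $E'\rtimes G$, and on $\mathcal K_F$ through $\widetilde G$. So it acts on $T_1\otimes_{S_1}\mathcal K_F$. In this algebra put
$$\tilde z=z+v(\omega),\qquad \widetilde T=S_1[\tilde z].$$
Then
$$A(\tilde z)=y+f.\tag{6}$$

The ring $S_1[X]/(A(X)-y-f)$ is local and finite free over $S_1$. By Lemma 6, its quotient by $(t,U_{E'},w,X)$ is $k$. So it equals $B_1[[X]]$. It is thus a domain integral over $S_1$. The kernel of its surjection onto $\widetilde T$ meets $S_1$ in zero, so that kernel is zero. Therefore
$$\widetilde T=B_1[[\tilde z]].$$

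For $g\in\widetilde G$ we have
$$g\tilde z-\theta(g)\tilde z=(gz-\theta(g)z)+\theta(g)\,v(c(g)),\tag{7}$$
where $v$ is extended $\mathcal K$-linearly. By (1), this element lies in $\mathcal K$. It is integral over $S_1$, so it lies in $S_1$. The subgroup $E'\times M\subset\widetilde H$ acts by $\tilde z\mapsto\tilde z+v(e)$. Hence $\widetilde H$ preserves $\widetilde T$.

This action is faithful, since $G$ is faithful on $S_1$ and $v$ is injective. Comparison of degrees gives
$$\widetilde T^{E'\times M}=S_1,\qquad \widetilde T^{E'\times\widetilde P}=R_1.$$

Finally, replace $\tilde z$ by its $\theta$-eigencomponent for $C$. By (7), this adds an element of the maximal ideal of $S_1$. By (6), that ideal lies in $(t,U_{E'},w,\tilde z^2)$. So $\tilde z$ remains a coordinate, and the translation formula is unchanged.

We have constructed an $\widetilde H$-disc over $B_1$ satisfying (M1). It remains to control inertia and remove the variables $w$.

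### Step 6. Inertia in codimension one

Put
$$\tilde y=\prod_{e\in E'}(\tilde z+v(e)),\qquad \widetilde D=\widetilde T^{E'}/(U_{E'})=O[[w,\tilde y]].$$
The ring $\widetilde D$ is finite free over $D$, and $\widetilde G$ acts on it by $O[[w]]$-automorphisms. Since $v(E')$ vanishes in $\widetilde D$, we have there
$$m\tilde y-\tilde y=v(m)^{|E'|}\qquad(m\in M).\tag{8}$$

**Lemma 7.** *Every height one prime of $\widetilde D$ has cyclic inertia group. The prime $(t)$ has trivial inertia group.*

*Proof.* Let $J$ be the inertia group of a height one prime, lying over the prime $(\pi)$ of $D$. By (8),
$$K:=J\cap M=\{m\in M:\pi\text{ divides }v(m)\}.$$

Let $\operatorname{in}(\pi)\in S^\circ[w]$ be the nonzero homogeneous part of $\pi$ of lowest degree in $w$. Initial forms are multiplicative, so $\operatorname{in}(\pi)$ divides $L_m$ for every $m\in K$.

If $\operatorname{in}(\pi)$ has positive degree, these linear forms are all proportional. So $|K|\le p$.

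Otherwise $\operatorname{in}(\pi)$ is a nonzero nonunit of $S^\circ$. Choose a height one prime $\mathfrak q$ containing it. This prime cannot contain both $a$ and $(x^\circ)^N$. So (5) gives $K\subset K(\mathfrak q)$.

If $\pi$ divides $\Delta_\beta$, we are in the second case with $\mathfrak q=\beta$. If $\pi=t$, we are in the second case with $\mathfrak q=(t)$. By Lemma 5, we conclude:
$$|K|\le p;\qquad K\subset M_\beta\ \text{ if }\pi\mid\Delta_\beta;\qquad K=0\ \text{ if }\pi=t.$$

The image of $J$ in $G$ lies in the inertia group of $(\pi)$. If $\pi\nmid\Delta$, that group is trivial, so $J=K$ is cyclic. This case includes $\pi=t$, where $J=1$.

Suppose now that $\pi\mid\Delta_\beta$. Then $\pi$ divides no other $\Delta_\gamma$, so the image of $J$ lies in $I_\beta$. Thus
$$J\subset J_\beta M,\qquad J\cap M\subset M_\beta.$$
If $M_\beta=0$, then $J$ embeds in the cyclic group $I_\beta$.

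If $M_\beta\ne0$, then $I_\beta$ fixes a nonzero vector of $M$. Since $G$ acts on $M$ by scalars of a finite field, $I_\beta$ acts trivially on $M$. Writing $M=M_\beta\oplus M'$, we get $J_\beta M=J_\beta\times M'$. The elements killed by $p$ in this abelian group form exactly $M$. So $J$ is abelian with at most $p$ elements killed by $p$. Its prime-to-$p$ part embeds in $C$. Hence $J$ is cyclic. ∎

### Step 7. Removing the extra variables

Let $\Sigma\subset\operatorname{Spec}\widetilde D$ consist of the primes with noncyclic inertia group, together with the primes that contain $t$ and have nontrivial inertia group. It is closed, because fixed loci are closed. By Lemma 7 it has codimension at least two.

Rename the variables $w$ as $w_1,\dots,w_{2r}$. The ring $\widetilde D$ is finite over
$$\Omega=O[[w,x^{|C|}]],$$
which has dimension $2r+2$. So the image $\Sigma'$ of $\Sigma$ in $\operatorname{Spec}\Omega$ is closed of dimension at most $2r$.

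Choose successively $h_i\in w_i+\mathfrak m_\Omega^2$ outside every nonmaximal minimal prime of $\Sigma'\cap V(h_1,\dots,h_{i-1})$. This is possible by the coset form of prime avoidance [Kap, Thm. 124], since none of these primes contains $\mathfrak m_\Omega^2$. Then $\Sigma'\cap V(h_1,\dots,h_{2r})$ contains at most the closed point.

By the implicit function theorem,
$$(h_1,\dots,h_{2r})=(w_1-\eta_1,\dots,w_{2r}-\eta_{2r}),$$
with each $\eta_i$ in the square of the maximal ideal of $O[[x^{|C|}]]$. The substitution $w_i\mapsto\eta_i$ is a $C$-equivariant map $R_1\to B_{E'}[[x]]$ satisfying the hypothesis of Lemma 1(b).

Base change $\widetilde T$ and $\widetilde T^{E'}$ along this map. We obtain $B_{E'}[[\tilde z]]$ and $B_{E'}[[\tilde y]]$. Modulo $U_{E'}$, the second ring is
$$\widetilde D/(h_1,\dots,h_{2r})=O[[\tilde y]].$$
No nonmaximal prime of this ring lies in $\Sigma$. So its height one primes have cyclic inertia groups, and $(t)$ has trivial inertia group. The action of $\widetilde G$ on it is therefore good.

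The group $E'$ still acts by the translations $v=av'+x^Nv''$, and $v$ is injective on $E'$. So $\widetilde H$ acts faithfully on $B_{E'}[[\tilde z]]$. By Lemma 1(b), this ring is a model for $(\widetilde G,E')$.

This proves Proposition 2, and with it Theorems B and A. ∎
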